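\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\Z{\mathbb Z}\def\C{\mathbb C}\def\one{\mathbf 1}
\def\Mod{\mathrm{Mod}}\def\Hom{\mathrm{Hom}}\def\End{\mathrm{End}}
\def\tr{\mathrm{tr}}\def\Tr{\mathrm{Tr}}

\begin{document}

\title{Quantum representations and characters\\ of the stable mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a converse to the Reshetikhin--Turaev construction. Every extremal projective character of the stable mapping class group that does not vanish on a Dehn twist is determined by a unitary braided fusion category with a balancing, which we reconstruct from the character. The large genus limits of the characters of unitary quantum representations are exactly the extremal characters that vanish neither on a Dehn twist nor on one explicit product of four twists. It follows that only finitely many extremal characters have modulus at least $\varepsilon$ on a Dehn twist.
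\end{abstract}

A unitary modular category $\cC$ gives, in every genus $g$, a finite dimensional projective unitary representation $V_\cC(\Sigma_g)$ of the mapping class group \cite{RT,Tu}. There is a large literature on the constituents of these representations. Roberts proved irreducibility for $SU(2)$ when the shifted level is prime \cite{Ro}. Andersen and Fjelstad showed that a Frobenius algebra with non-trivial torus partition function forces reducibility in all positive genera \cite{AF}. Later results on irreducibility and density include \cite{Ko,KS,RR,DGS}.

All of this starts from a category. Here we ask the opposite question: which unitary representations of mapping class groups are quantum, and can the category be recovered from representation theory alone? Classification results for linear representations concern small dimensions, see \cite{Kk} for dimension at most $3g-3$ and \cite{Br} for the kernels in dimension at most $g(g-1)$. Quantum representations have exponential dimension and lie far beyond this range.

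We answer the question for characters in the limit of large genus, in the spirit of Thoma's theorem on the infinite symmetric group \cite{Th}. Let $G$ be the universal central extension of the stable mapping class group. A \emph{character} of $G$ is a positive definite class function $\tau$ with $\tau(1)=1$. Every character is an average of extremal ones. Normalised traces of projective unitary representations of genus $g\to\infty$ converge along subsequences to characters of $G$. For the quantum representations the limit
\[
\tau_\cC(\varphi)=\lim_{g\to\infty}\frac{\tr(\varphi\,|\,V_\cC(\Sigma_g))}{\dim V_\cC(\Sigma_g)}
\]
exists and is extremal.

Let $t\in G$ be the standard lift of a non-separating Dehn twist. Take a four-holed sphere with connected complement, let $t_a,t_b,t_c,t_d$ be its boundary twists, and put $\psi=t_at_bt_c^{-1}t_d^{-1}$. There are two main theorems.

\begin{theorem}\label{thm:RT}
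An extremal character $\tau$ of $G$ equals $\tau_\cC$ for some unitary modular category $\cC$ if and only if $\tau(t)\neq0$ and $\tau(\psi)\neq0$.
\end{theorem}

The condition on $\psi$ cannot be omitted (section~\ref{sec:ex}). Without it we still get a category, but its twist need not be a ribbon twist and it may contain a transparent fermion. We call such data a \emph{balanced pair} $(\cE,\vartheta)$, see definition~\ref{def:pair}. Let $P_n$ be a disc with $n$ holes, embedded with connected complement. Its mapping class group acts on $n$-fold tensor products in $\cE$.

\begin{theorem}\label{thm:main}
Let $\tau$ be an extremal character of $G$ with $\tau(t)\neq0$. Then there is a balanced pair $(\cE,\vartheta)$ such that for all $n$ and all $\beta\in\Mod(P_n)$
\begin{equation}\label{eq:planar}
\tau(\beta)=\sum_{W_1,\dots,W_n}\ \prod_{j=1}^n\frac{d_{W_j}}{\dim\cE}\ \Tr\big(\beta\,|\,W_1\otimes\dots\otimes W_n\big),
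\end{equation}
where the $W_j$ run over the simple objects. No other extremal character satisfies \eqref{eq:planar}. Moreover $|\tau(t)|^{2}=\epsilon/\dim\cE$, where $\epsilon\in\{1,2\}$ is the number of transparent simple objects.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[a)] For each $\varepsilon>0$, only finitely many extremal characters of $G$ satisfy $|\tau(t)|\geq\varepsilon$. Every non-trivial extremal character satisfies $|\tau(t)|\le1/\sqrt2$.
\item[b)] Take any sequence of finite dimensional projective unitary representations of mapping class groups of closed surfaces of genus tending to infinity. Along a subsequence, their normalised traces converge to a convex combination $w_0\tau_0+\sum_{j\geq1}w_j\tau_j$. Here each $\tau_j$, $j\ge1$, is an extremal character given by a balanced pair, and $\tau_0$ is an average of extremal characters that vanish on $t$.
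\end{itemize}
\end{corollary}

\begin{remark}
These are statements about the stable limit, and we do not classify representations in any fixed genus. We do not describe the characters with $\tau(t)=0$, and we do not prove that every balanced pair occurs.
\end{remark}

No gluing axiom, finiteness assumption or set of colours is given to us at the outset. The main step, proposition~\ref{prop:r}, produces a braiding from the character. We exchange two curves by a product of four Dehn twists and average this exchange over one side of the curves. The average is non-zero because $\tau(t)\neq 0$, and it lies in the von Neumann algebra of the other side. Its support defines the relation ``the two curves have the same colour''. This relation has finitely many classes, and they generate the category.

Several ideas come from earlier work. Multiplicativity of extremal characters is due to Thoma \cite{Th}. De Finetti arguments for braid groups are developed in \cite{GK}, and the bound on the number of colours is modelled on the statistics parameter of Doplicher, Haag and Roberts \cite{DHR}. The passage from a positive Markov trace to a semisimple category follows Wenzl and Turaev \cite{We,TW}, and transparent objects are removed by M\"uger's construction \cite{Mu}. Modular functors with a non-ribbon balancing appear in \cite{MW}. For finite classical groups, the link between large character ratios and Weil representations is studied in \cite{GH}.

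\section{Preliminaries}

\subsection{The stable mapping class group}

Let $\Sigma$ be the oriented surface with infinite genus, one end and no boundary. Then $G$ is the universal central extension of its compactly supported mapping class group. We use the following facts from \cite{Ge}. The group $G$ is generated by lifts $t_\gamma$ of the Dehn twists about non-separating curves, with $gt_\gamma g^{-1}=t_{g(\gamma)}$. These lifts satisfy the lantern relation whenever all seven curves are non-separating. The kernel of the extension is generated by the element $\kappa$ in the chain relation
\begin{equation}\label{eq:chain}
(t_1t_\eta t_2)^4=\kappa\,t_{\delta_+}t_{\delta_-}.
\end{equation}
Here $\gamma_1,\eta,\gamma_2$ is a chain of three curves whose neighbourhood has boundary $\delta_+\cup\delta_-$. The group $G$ is the direct limit of the corresponding extensions for surfaces of genus $g\geq4$ with one boundary component. A projective unitary representation in genus $g$ lifts uniquely to this extension.

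For a subsurface $S$, let $G(S)$ be the subgroup generated by the $t_\gamma$ with $\gamma\subset S$. A compact subsurface is \emph{good} if its complement is connected. Every compact surface without closed components has a good embedding in $\Sigma$, and it is unique up to the action of $G$. So the value of a character on a word in twists depends only on a good surface containing the curves and on their position in it.

The group $\Mod(P_n)$ is the framed pure braid group. It is presented by Dehn twists subject to disjointness and lantern relations \cite{Lu}, so a good embedding of $P_n$ gives a homomorphism $\Mod(P_n)\to G$. We write $t_j$ for the twist about the $j$-th hole and $t_J$ for the twist about the curve that encloses a set $J$ of consecutive holes.

\subsection{Characters and the Markov property}

A character $\tau$ extends to a faithful trace on the von Neumann algebra $M$ generated by its GNS representation. It is extremal exactly when $M$ is a factor. We put $\|x\|_2^2=\tau(x^*x)$ and
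\[ z=\tau(t). \]

\begin{lemma}\label{lem:mult}
A character is extremal if and only if $\tau(xy)=\tau(x)\tau(y)$ whenever $x\in G(S)$, $y\in G(S')$, and $S,S'$ are disjoint with good union.
\end{lemma}
\begin{proof}
Move $S'$ to infinity by elements of $G$ that fix $S$. The resulting conjugates $y_k$ of $y$ eventually commute with each element of $G$. If $M$ is a factor they therefore converge weakly to $\tau(y)$, while $\tau(xy_k)=\tau(xy)$.

Conversely, write a multiplicative $\tau$ as an average $\int\tau'$ of extremal characters. Taking for $y$ a distant copy of $x^{-1}$ gives $|\tau(x)|^2=\int|\tau'(x)|^2$. Hence $\tau'=\tau$ almost surely.
\end{proof}

\begin{lemma}[Markov property]\label{lem:markov}
Let $\tau$ be extremal. Let a good surface $S'$ be obtained from $S$ by attaching a $1$-handle, and let $\gamma\subset S'$ cross its cocore once. Then for $x\in G(S)$
\[ \tau(xt_\gamma)=z\,\tau(x),\qquad \tau(xt_\gamma^{-1})=\bar z\,\tau(x). \]
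\end{lemma}
\begin{proof}
Cut the handle lengthwise into $N$ strips and take a good embedding of the result. Let $\gamma_k$ be the parallel copy of $\gamma$ through the $k$-th strip. Then $\tau(xt_{\gamma_k})=\tau(xt_\gamma)$. For $k\ne l$ the curves $\gamma_k,\gamma_l$ are disjoint with connected complement, so $\tau(t_{\gamma_k}t_{\gamma_l}^{-1})=|z|^2$. Thus $\|N^{-1}\sum_kt_{\gamma_k}-z\|_2^2\le 1/N$. Let $N\to\infty$.
\end{proof}

The lemma applies whenever some properly embedded line in $\Sigma$ meets $\gamma$ transversally in one point and misses the curves occurring in $x$.

\subsection{Balanced pairs}

A unitary braided category has a canonical ribbon twist $\theta$, for which the trace $\Tr$ and the dimensions $d_W$ are positive. A \emph{balancing} is a natural unitary automorphism $\vartheta$ of the identity with
\[ \vartheta_{X\otimes Y}=c_{Y,X}c_{X,Y}(\vartheta_X\otimes\vartheta_Y). \]
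Every balancing has the form $\vartheta=\theta\chi$ with $\chi$ a character of the universal grading group. For simple $W$ we then have
\begin{equation}\label{eq:dual}
\vartheta_W\vartheta_{W^*}=\theta_W^2,\qquad \vartheta_W/\vartheta_{W^*}=\chi_W^2 .
\end{equation}
A balancing defines a natural action of $\Mod(P_n)$ on $W_1\otimes\dots\otimes W_n$. Pure braids act by the braiding, and $t_J$ acts by $\vartheta$ on the factors in $J$.

Put $\lambda(X,Y)=\Tr(c_{Y,X}c_{X,Y})/d_Xd_Y$. Then $|\lambda(X,Y)|\leq1$, and $\lambda(X,Y)=1$ exactly when the double braiding is the identity. An object is \emph{transparent} if its double braiding with every object is the identity. In a fusion category $\cE$ put $\pi_W=d_W^2/\dim\cE$. It is standard that for simple $Y$
\begin{equation}\label{eq:kill}
\sum_W\pi_W\lambda(Y,W)=\begin{cases}1&\text{if $Y$ is transparent,}\\0&\text{otherwise.}\end{cases}
\end{equation}

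\begin{definition}\label{def:pair}
A \emph{balanced pair} is a unitary braided fusion category $\cE$ with a balancing $\vartheta$, satisfying two conditions. The transparent simple objects are $\one$ and possibly one invertible object $f$ with $\theta_f=-1$. If $f$ is present, then $\vartheta_f=1$.
\end{definition}

A unitary modular category with $\vartheta=\theta$ is a balanced pair. Note that $f\otimes W\not\cong W$ for simple $W$, since the two objects have opposite ribbon twists.

\begin{lemma}\label{lem:F}
Suppose that an extremal character $\tau$ satisfies \eqref{eq:planar}. Then $|z|^2=\epsilon/\dim\cE$, and
\begin{equation}\label{eq:F}
F(j,k):=\tau(t_{123}t_3^{-1}t_1^jt_2^k)=|z|^2\sum_W\pi_W\,\vartheta_W^j\vartheta_{W^*}^k .
\end{equation}
In particular $\tau(\psi)=|z|^2$ if $\chi^2=1$, and $\tau(\psi)=0$ otherwise.
\end{lemma}
\begin{proof}
The element $t_{123}t_3^{-1}$ acts as $\vartheta_{W_1\otimes W_2}$ times the double braiding of $W_1\otimes W_2$ with $W_3$. By \eqref{eq:kill}, summing over $W_3$ leaves the projection onto the transparent part of $W_1\otimes W_2$, on which $\vartheta=1$. This projection has trace $1$ if $W_2$ is $W_1^*$ or $f\otimes W_1^*$, and trace $0$ otherwise. We get \eqref{eq:F} with $\epsilon/\dim\cE$ in place of $|z|^2$. But $F(0,0)=|z|^2$ by lemma~\ref{lem:mult}.

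Finally $\tau(\psi)=F(1,-1)=|z|^2\sum_W\pi_W\chi_W^2$, and all components of the universal grading have the same dimension.
\end{proof}

\subsection{The characters of quantum representations}

Let $\cC$ be a unitary modular category and $D=\sqrt{\dim\cC}$. We normalise the quantum representations so that $t_\gamma$ acts by $\theta_W$ on the summand where $\gamma$ has colour $W$.

\begin{lemma}\label{lem:RT}
The limit $\tau_\cC$ exists. It is an extremal character and satisfies \eqref{eq:planar} for the pair $(\cC,\theta)$.
\end{lemma}
\begin{proof}
Let $S$ be good and $\varphi\in G(S)$, and write $e$ for the Euler characteristic. By the gluing formula, the trace of $\varphi$ is a sum over colourings $b$ of $\partial S$ of $\tr(\varphi|V_\cC(S;b))$ times the dimension of the space of the complement. By the Verlinde formula that dimension is $\sum_iS_{0i}^{\,e(\Sigma_g)-e(S)}\prod_jS_{ib_j}$, up to complex conjugation of the entries. The invertible objects $i$ dominate as $g\to\infty$. For them $\prod_jS_{ib_j}=\prod_jd_{b_j}/D$ whenever $V_\cC(S;b)\neq0$. Hence
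\[
\tau_\cC(\varphi)=D^{e(S)}\sum_b\ \prod_j\frac{d_{b_j}}{D}\ \tr\big(\varphi\,|\,V_\cC(S;b)\big).
\]
This is multiplicative under disjoint unions, so $\tau_\cC$ is extremal. For $S=P_n$ it is \eqref{eq:planar}.
\end{proof}

\section{Reconstruction of the category}

Until the end of section~\ref{sec:proofmain}, $\tau$ is an extremal character with $z\neq0$.

\subsection{Exchange operators}

Write $\Sigma=\Sigma_+\cup\Sigma_-$. Here $\Sigma_\pm$ are connected one-ended surfaces of infinite genus, glued along infinitely many curves $\gamma_1,\gamma_2,\dots$ which we call \emph{holes}. Put $t_a=t_{\gamma_a}$. Let $M_+\subset M$ be the von Neumann algebra generated by $G(\Sigma_+)$. Each $t_a$ is central in $M_+$.

Let $\alpha\subset\Sigma_+$ be an arc joining different holes $\gamma_a,\gamma_b$, and let $\beta\subset\Sigma_-$ be an arc with the same endpoints. Put $\eta=\alpha\cup\beta$ and
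\[ \sigma(\alpha,\beta)=t_\eta t_at_bt_\eta . \]
The twists $t_a,t_\eta,t_b$ satisfy the relations of the braid group on four strands, in which $\sigma$ is the crossing of two pairs of strands. Hence $\sigma(\alpha,\beta)$ exchanges the two holes and preserves $\Sigma_\pm$. It acts on $\Sigma_+$ as the half twist along $\alpha$, and on $\Sigma_-$ as the half twist along $\beta$.

Conjugation by $\sigma(\alpha,\beta)$ is thus an automorphism $s_\alpha$ of $M_+$ that does not depend on $\beta$. Its square is conjugation by $A_\alpha=t_{\delta}t_a^{-1}t_b^{-1}$, where $\delta\subset\Sigma_+$ encloses $\gamma_a\cup\alpha\cup\gamma_b$. The group $G(\Sigma_-)$ acts transitively on the arcs $\beta$ with given endpoints, and $G(\Sigma_+)$ acts transitively on the arcs $\alpha$.

\begin{lemma}\label{lem:destab}
Let $x\in G(\Sigma_+)$. Suppose that some proper ray in $\Sigma_+$ starts on $\gamma_b$ and misses $\alpha$ and the curves occurring in $x$. Then $\tau(x\,\sigma(\alpha,\beta))=z^2\tau(xt_a^2)$.
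\end{lemma}
\begin{proof}
Extend the ray into $\Sigma_-$, missing $\beta$. Lemma~\ref{lem:markov} removes $t_b$ and leaves
\[ z\,\tau(xt_\eta t_at_\eta)=z\,\tau(xt_at_\eta t_a). \]
A line in $\Sigma_-$ that crosses $\beta$ once now removes $t_\eta$.
\end{proof}

\begin{proposition}\label{prop:r}
There are elements $r(\alpha)\in M_+$ of norm at most $1$, depending only on the isotopy class of $\alpha$, with the following properties.
\begin{itemize}
\item[a)] $r(\alpha)\,x=s_\alpha(x)\,r(\alpha)$ for all $x\in M_+$.
\item[b)] $g\,r(\alpha)\,g^{-1}=r(g\alpha)$ for all $g\in G$ that preserve $\Sigma_+$.
\item[c)] $\tau(x\,r(\alpha))=\tau(x\,\sigma(\alpha,\beta))$ for all $x\in M_+$ and all $\beta$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose arcs $\beta_1,\dots,\beta_N\subset\Sigma_-$ with the endpoints of $\alpha$, disjoint elsewhere, and with connected complement in $\Sigma_-$. Choose them so that $\alpha,\beta_1,\dots,\beta_N$ have the same cyclic order at both endpoints. We claim that
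\begin{equation}\label{eq:gram}
\tau\big(\sigma(\alpha,\beta_k)^{-1}\sigma(\alpha,\beta_l)\big)=|z|^2\qquad(k\neq l).
\end{equation}
By the choice of cyclic orders, the theta graph $\alpha\cup\beta_k\cup\beta_l$ has a one-holed torus as neighbourhood, and its three cycles meet pairwise once. Let $\nu$ be the cycle $\beta_k\cup\beta_l$, pushed into $\Sigma_-$. One of $t_\nu^{\pm1}$ carries $\alpha\cup\beta_k$ to $\alpha\cup\beta_l$, and it fixes the holes. So with $\sigma=\sigma(\alpha,\beta_k)$, the element in \eqref{eq:gram} is
\[ \sigma^{-1}t_\nu^{\pm1}\sigma\, t_\nu^{\mp1}=t_{\nu'}^{\pm1}t_\nu^{\mp1},\qquad \nu'=\sigma^{-1}(\nu). \]
A neighbourhood of $\gamma_a\cup\gamma_b\cup\beta_k\cup\beta_l$ in $\Sigma_-$ is a good four-holed sphere. In it $\nu$ meets $\beta_k$ once, so $\nu$ meets its image $\nu'$ under the half twist twice. The arc joining the two boundary components on one side of $\nu$ then crosses $\nu'$ once. Lemma~\ref{lem:markov} gives \eqref{eq:gram}.

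Put $r_N=N^{-1}\sum_k\sigma(\alpha,\beta_k)$. Then $\|r_N\|_2^2=|z|^2+O(1/N)$.

Now choose a family $\alpha_1,\dots,\alpha_{N'}\subset\Sigma_+$ of the same kind, with the same endpoints. Write $\alpha_j=g_j\alpha$ with $g_j\in G(\Sigma_+)$. The element
\[ w_j=\sigma(\alpha,\beta)^{-1}\sigma(\alpha_j,\beta)=s_\alpha^{-1}(g_j)\,g_j^{-1} \]
lies in $G(\Sigma_+)$ and does not depend on $\beta$. Put
\[ u_{N'}=\frac1{N'}\sum_jt_a^2w_j^{-1}\ \in M_+ . \]
By \eqref{eq:gram} with the two sides interchanged, $\|u_{N'}\|_2^2=|z|^2+O(1/N')$. Moreover $\sigma(\alpha,\beta_k)w_j=\sigma(\alpha_j,\beta_k)$, and $\tau(\sigma(\alpha_j,\beta_k)t_a^{-2})=z^2$ by lemma~\ref{lem:destab}. Hence $\tau(r_Nu_{N'}^*)=z^2$, and so
\[ \big\|r_N-(z/\bar z)\,u_{N'}\big\|_2^2=O(1/N+1/N'). \]
It follows that $r_N$ converges to an element $r(\alpha)$ of $M_+$, and that the limit is independent of the families chosen. This independence gives b). Property a) holds for each $r_N$. So does c), because the $\sigma(\alpha,\beta)$ are all conjugate under $G(\Sigma_-)$, which commutes with $M_+$.
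\end{proof}

\subsection{Colours}

Let $Z=L^\infty(\Omega)$ be the centre of $M_+$. Disintegrate $M_+$ into finite factors $M_\omega$, $\omega\in\Omega$, with traces $\tau_\omega$. Each finitary permutation of the holes is realised by an element of $G$ that preserves $\Sigma_+$. So these permutations act on $Z$ and preserve the measure, and $s_\alpha$ acts as the transposition $(ab)$.

By proposition~\ref{prop:r}a), $r(\alpha)^*r(\alpha)$ is central in $M_+$. By b), its support $e_{ab}\in Z$ depends only on $\{a,b\}$. On $e_{ab}M_+$ the polar part of $r(\alpha)$ is a unitary that implements $s_\alpha$. In particular $(ab)$ acts trivially on $e_{ab}Z$, and hence $e_{ab}e_{bc}=e_{ab}e_{ac}$.

Thus the condition $e_{ab}(\omega)=1$ defines a random equivalence relation on the holes, whose law is invariant under permutations. We call its classes \emph{colours}. By Kingman's theorem \cite{Ki}, almost surely every colour $i$ has an asymptotic frequency $p_i$. Given the frequencies, the holes fall into the colours of positive frequency independently.

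A \emph{placement} is an embedding of $P_n$ in $\Sigma_+$ that sends the inner boundary components to holes. Every placement is good. Given a placement of $P_n$ and $m\geq1$, fix a proper ray in $\Sigma_+$ that leaves its outer boundary. For large $k$, extend the placement to one of $P_{n+m}$ with new holes $\gamma_{km+1},\dots,\gamma_{km+m}$. Do this by a band along an initial segment of the ray, in such a way that the rest of the added part leaves every compact set as $k\to\infty$. We call this a \emph{receding sequence}. For $n=0$ it is just a sequence of placements going to infinity.

Take $m=1$, and let $\alpha_k$ be the standard arc from the last old hole $\gamma_a$ to the new hole. By lemma~\ref{lem:destab} and proposition~\ref{prop:r}c),
\begin{equation}\label{eq:weak}
r(\alpha_k)\longrightarrow z^2t_a^2\quad\text{weakly in }M_+ .
\end{equation}
The function $\tau_\omega(r(\alpha_k))$ is bounded by $1$ and vanishes unless the two holes have the same colour. Taking Ces\`aro means, we see that the colour of $\gamma_a$ almost surely has frequency at least $|z|^2$. So \emph{there are at most $|z|^{-2}$ colours, and each is carried by infinitely many holes}.

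From now on $\omega$ is a point at which the countably many almost sure statements of this section hold. All colour-preserving half twists act on $M_\omega$ by inner automorphisms. Therefore any two placements with the same sequence of colours are related by an inner automorphism of $M_\omega$, which also matches the elements $r(\alpha)$.

In particular, $t_a$ is a scalar $\vartheta_i$ in $M_\omega$ that depends only on the colour $i$ of $\gamma_a$. If $\alpha$ joins two holes of colour $i$, then $r(\alpha)^2A_\alpha^{-1}$ is central. It is thus a non-zero scalar depending only on $i$. Choose a square root $\ell_i$ of it and put $R(\alpha)=\ell_i^{-1}r(\alpha)$. This is a unitary with $R(\alpha)^2=A_\alpha$.

\begin{lemma}\label{lem:rho}
Take a placement with colour sequence $c$, and let $B_c$ be the group of braids that preserve $c$. The representation of the pure braid group in $M_\omega$ extends to a unitary representation $\rho_c$ of $B_c$ which sends the half twist along $\alpha$ to $R(\alpha)$.
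\end{lemma}
\begin{proof}
Consider the group of pairs $(b,u)$, where $b\in B_c$ and $u$ is a unitary of $M_\omega$ implementing the action of $b$. It contains the pure braid group as a normal subgroup. The quotient is a central extension by $U(1)$ of the group $Y$ of permutations that preserve $c$.

Arcs with the same end holes are related by pure braids. So the class of the pair given by $R(\alpha)$ depends only on the end holes. These classes are involutions, and by proposition~\ref{prop:r} they conjugate each other as the corresponding transpositions do. They therefore satisfy the Coxeter relations of $Y$ and split the extension. The preimage of the splitting is the graph of $\rho_c$.
\end{proof}

Put $\tr_c(b)=\tau_\omega(\rho_c(b))$. We extend this to framed braids by letting a twist on a strand of colour $i$ act as $\vartheta_i$. It is a positive definite function on $B_c$ and is independent of the placement. Hence it is invariant under conjugation by arbitrary braids, with $c$ permuted accordingly. It is unchanged when an idle strand is added. It is also multiplicative under juxtaposition of braids, by the proof of lemma~\ref{lem:mult} applied to the factor $M_\omega$.

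Define $d_i>0$ and $\theta_i\in U(1)$ by
\begin{equation}\label{eq:theta}
p_i\,\ell_i\,\theta_i/d_i=z^2\vartheta_i^2 .
\end{equation}

\begin{lemma}\label{lem:avg}
Let $c$ have length $n$ and let $b\in B_c$.
\begin{itemize}
\item[a)] $\tau(\beta)=\sum_{c'}p_{c'_1}\cdots p_{c'_m}\,\tr_{c'}(\beta)$ for all $\beta\in\Mod(P_m)$.
\item[b)] If $c_n=i$ and $\sigma_n$ is the last braid generator on $n+1$ strands, then $\tr_{(c,i)}(b\sigma_n^{\pm1})=\theta_i^{\pm1}d_i^{-1}\,\tr_c(b)$.
\item[c)] Let $w$ be a pure braid on $n+1$ strands, and let $w'$ be obtained by doubling its last strand. Then
\[ \sum_ip_i\,\tr_{(c,i)}(bw)=\sum_{i,j}p_ip_j\,\tr_{(c,i,j)}(bw'). \]
\item[d)] If a curve $\gamma\subset P_{n+1}$ encloses the first $n'$ holes and the last hole, passing above the others, then $\sum_ip_i\,\tr_{(c,i)}(b\,t_\gamma)=z\,\tr_c(b)$.
\end{itemize}
\end{lemma}
\begin{proof}
All four parts use the same argument. Suppose a bounded sequence $x_k$ tends weakly to $0$ in $M_+$, and let $y\in M_+$. Then the functions $\tau_\omega(yx_k)$ tend weakly to $0$ in $L^2(\Omega)$. If their Ces\`aro means converge almost everywhere, the limit is $0$. We take for $y$ a product of pure braids, elements $r(\alpha)$ and their adjoints that represents a non-zero multiple of $\rho_c(b)$. Along a receding sequence the new holes take the colours $c'$ with frequency $\prod_jp_{c'_j}$, so the Ces\`aro limits are the weighted sums in the statement. It remains to identify the weak limits.

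For a), receding copies of $\beta$ converge weakly to $\tau(\beta)$ by lemma~\ref{lem:mult}. For b), use \eqref{eq:weak}, \eqref{eq:theta} and their complex conjugates. For d), receding copies of $t_\gamma$ converge weakly to $z$ by lemma~\ref{lem:markov}, applied to a distant line through the new hole.

For c), use the same ray for $m=1$ and $m=2$. The braid $w'$ is the copy of $w$ in the embedded $P_{n+1}$ whose last boundary component is the curve around the two new holes. Let $S$ be a good surface that contains $P_n$ and meets the ray in an initial segment. Such surfaces exhaust $\Sigma$. For large $k$, the unions of $S$ with the two copies of $P_{n+1}$ are good, and they are diffeomorphic relative to $S$. Hence $\tau(xw_k)=\tau(xw_k')$ for $x\in G(S)$. So $w_k-w_k'$ tends weakly to $0$.
\end{proof}

\subsection{A ribbon category}

Put $d_c=\prod_jd_{c_j}$. By lemma~\ref{lem:avg}b) and Markov's theorem,
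\[ J(\text{closure of }b)=d_c\,\tr_c(b) \]
is an invariant of framed, oriented, coloured links, where closed braids carry the blackboard framing. A positive kink on a component of colour $i$ multiplies $J$ by $\theta_i$. The invariant is multiplicative under split unions, and reflection with reversal of orientations conjugates it.

Consider the ribbon category of linear combinations of coloured, framed, oriented tangles. Reflection gives an antilinear involution $*$, and applying $J$ to closures gives a trace $\Tr$. Divide by the tensor ideal of morphisms $T$ with $\Tr(TT')=0$ for all $T'$. We write $X_i$ for the upward strand of colour $i$, and $X_c=X_{c_1}\otimes\dots\otimes X_{c_n}$.

We will twice use the fact that Alexander's braiding algorithm does not move the parts of a link that already wind positively around the axis. It follows that every tangle in $\End(X_c)$ is, up to framing, a partial closure of a braid. It also follows that a link with an unknotted component is the closure of a braid in which that component is a single strand.

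\begin{proposition}\label{prop:D}
After adding direct sums and subobjects, the quotient is a semisimple unitary ribbon category $\cD$ with simple unit and finite dimensional morphism spaces.
\end{proposition}
\begin{proof}
We first show that $\Tr(TT^*)\geq0$. By bending and braiding the endpoints we may assume $T\in\End(X_c)$. Write $T=\sum_ma_mT_m$, where $T_m$ is the partial closure of a braid $b_m$ with additional strands coloured $c^m$.

To the right of $c$, place $N$ copies of each block $c^m$. Let $b_m^{(k)}$ be the braid that moves the $k$-th copy of $c^m$ over the intervening strands, performs $b_m$, and moves it back. For $k\neq l$, the closure of $b_m^{(k)}(b_{m'}^{(l)})^{-1}$ is the closure of $T_mT_{m'}^*$ together with split unknots from the idle strands. So for $x=N^{-1}\sum_{k,m}a_md_{c^m}b_m^{(k)}$ we have
\[ 0\le\tr(xx^*)=d_c^{-1}\Tr(TT^*)+O(1/N). \]
Thus $\Tr$ is positive, and it is faithful on the quotient.

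Now let $v_1,\dots,v_k\in\Hom(\one,X)$ be orthonormal. Then $q=\sum_jv_jv_j^*$ is a projection, so $k=\Tr\, q\leq\Tr(\mathrm{id}_X)$. Hence all morphism spaces are finite dimensional. The endomorphism algebras have faithful positive traces and are therefore $C^*$-algebras.
\end{proof}

A tangle carries each colour from one endpoint to another. So the scalars $\chi_{X_i}=\vartheta_i/\theta_i$ and $\chi_{X_i^*}=\theta_i/\vartheta_i$ define a monoidal automorphism $\chi$ of the identity of $\cD$. Let $\vartheta=\theta\chi$ be the corresponding balancing. By construction,
\begin{equation}\label{eq:trc}
\tr_c(\beta)=d_c^{-1}\,\Tr(\beta\,|\,X_c)\qquad\text{for }\beta\in\Mod(P_n).
\end{equation}

\begin{proposition}\label{prop:kill}
Let $T$ be a simple object of $\cD$.
\begin{itemize}
\item[a)] $\sum_ip_i\lambda(T,X_i)$ equals $1$ if $T$ is transparent, and $0$ otherwise.
\item[b)] If $T$ is transparent, then $\vartheta_T=1$.
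\end{itemize}
\end{proposition}
\begin{proof}
Let $\Phi$ be the natural endomorphism of the identity given by an encircling loop coloured $\sum_i(p_i/d_i)X_i$. It acts on $T$ as the scalar in a). Compose $\Phi$ with any tangle, take the closure, and braid the link so that the loop is a single strand. Lemma~\ref{lem:avg}c) says that doubling the loop does not change $J$. Hence $\Phi^2=\Phi$, and $\Phi_T\in\{0,1\}$. The $p_i$ are positive with sum $1$, and $|\lambda|\leq1$. So $\Phi_T=1$ exactly when $T$ has trivial double braiding with all the $X_i$. These generate $\cD$, which proves a).

Next apply lemma~\ref{lem:avg}d) to the braids whose partial closures span $\End(X_c)$. It gives, for every simple summand $Y$ of any $X_c$,
\begin{equation}\label{eq:blow}
\vartheta_Y\sum_ip_i\,\vartheta_i\,\lambda(Y,X_i)=z .
\end{equation}
The object $T$ is a summand of some $X_c\otimes X_{c'}^*$. So there are simple summands $Y$ of $X_c$ and $Y'$ of $X_{c'}$ such that $Y$ is a summand of $T\otimes Y'$. If $T$ is transparent, then $\lambda(Y,X_i)=\lambda(Y',X_i)$ and $\vartheta_Y=\vartheta_T\vartheta_{Y'}$. Since $z\neq0$, equation \eqref{eq:blow} gives $\vartheta_T=1$.
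\end{proof}

\subsection{Proof of theorem \ref{thm:main}}\label{sec:proofmain}

\paragraph{Existence.}
Let $\mathcal S\subset\cD$ be the symmetric subcategory of transparent objects with $\theta=1$. We use M\"uger's crossed product \cite{Mu}, which rests on Doplicher--Roberts duality and does not require finiteness. It gives a semisimple unitary ribbon category $\cE$ with simple unit and a unitary braided functor $Q:\cD\to\cE$. Every object of $\cE$ is a summand of some $QX$, and
\[ \Hom(QX,QY)=\bigoplus_{T\in\mathcal S\text{ simple}}\Hom(T\otimes X,Y)\otimes\C^{d_T}. \]
In particular $Q$ sends $\mathcal S$ to multiples of $\one$. By proposition~\ref{prop:kill}b), $\chi=1$ on $\mathcal S$. So $\chi$ and $\vartheta$ descend to $\cE$.

A product of two transparent objects with $\theta=-1$ lies in $\mathcal S$. If such objects exist, $Q$ therefore sends them all to multiples of one invertible object $f$. It is transparent, with $\theta_f=-1$ and $\vartheta_f=1$. We say that $W$ and $f\otimes W$ lie in the same \emph{class}.

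Write
\[ \sum_i\frac{p_i}{d_i}\,[QX_i]=\sum_W\frac{\mu_W}{d_W}\,[W], \]
so that $\mu$ is a finitely supported probability measure on the simple objects of $\cE$. Each simple $Y\in\cE$ is a summand of $QT$ for some simple $T$. By proposition~\ref{prop:kill}a), the sum $\sum_W\mu_W\lambda(Y,W)$ is $1$ if $Y$ is $\one$ or $f$, and $0$ otherwise. In particular $\cE$ has no other transparent simple objects.

For simple $W$, the function $Y\mapsto d_Y\lambda(Y,W)$ is a character of the fusion ring. Decomposing $Y\otimes Y'^*$, we obtain
\[
\sum_W\mu_W\,\lambda(Y,W)\overline{\lambda(Y',W)}=\begin{cases}d_Y^{-2}&\text{if $Y$ and $Y'$ lie in the same class,}\\0&\text{otherwise.}\end{cases}
\]
So representatives of different classes give linearly independent functions on the finite support of $\mu$. Hence $\cE$ has finitely many simple objects, and $(\cE,\vartheta)$ is a balanced pair.

The number $\lambda(Y,W)$ depends only on the classes of $Y$ and $W$, and we have just seen that the resulting square matrix is invertible. By \eqref{eq:kill}, $\mu$ and $\pi$ have the same image under this matrix. They therefore give the same mass to each class.

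Lemma~\ref{lem:avg}a) and \eqref{eq:trc} now give
\[
\tau(\beta)=\sum_{W_1,\dots,W_n}\ \prod_j\frac{\mu_{W_j}}{d_{W_j}}\ \Tr(\beta\,|\,W_1\otimes\dots\otimes W_n).
\]
The trace depends only on the classes of the $W_j$, because $f$ is transparent and $\vartheta_f=1$. So we may replace $\mu$ by $\pi$, which gives \eqref{eq:planar}. The formula for $|z|$ is part of lemma~\ref{lem:F}.

\paragraph{The central character.}
We show that the scalar $\tau(\kappa)$ is determined by the restrictions of $\tau$ to the groups $\Mod(P_n)$. Let $\sigma=\sigma(\alpha,\beta)$ exchange $\gamma_1$ and $\gamma_2$. Let $\delta_\pm\subset\Sigma_\pm$ be the boundary curves of a neighbourhood of the chain.

In $M_\omega$, the element $t_1^jt_2^kt_{\delta_+}^{-1}r(\alpha)$ vanishes unless the two holes have a common colour $i$. In that case $t_{\delta_+}=\vartheta_i^2R(\alpha)^2$, so its trace is $\vartheta_i^{j+k-2}\ell_i\theta_i^{-1}d_i^{-1}$. Average this over disjoint pairs of holes, which does not change the integral over $\Omega$. By \eqref{eq:theta}, \eqref{eq:dual} and \eqref{eq:F}, the average is
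\[
\sum_ip_i^2\,\vartheta_i^{j+k-2}\ell_i\theta_i^{-1}d_i^{-1}=z^2\sum_ip_i\,\vartheta_i^{j+k}\theta_i^{-2}=\frac z{\bar z}\,F(j+k-1,-1).
\]
The right-hand side does not depend on $\omega$. So proposition~\ref{prop:r}c) gives
\begin{equation}\label{eq:half}
\tau(t_1^jt_2^kt_{\delta_\pm}^{-1}\sigma)=\frac z{\bar z}\,F(j+k-1,-1).
\end{equation}
The formula for $\delta_-$ follows from that for $\delta_+$, because the hyperelliptic involution of the two-holed torus exchanges them and preserves the chain.

In the braid group $(t_1t_\eta t_2)^4=\sigma^2t_1^2t_2^2$, so \eqref{eq:chain} can be written as
\[ t_1t_{\delta_+}^{-1}\sigma=\kappa\,\big(\sigma\,t_{\delta_-}^{-1}t_2^2t_1\big)^{-1}. \]
Taking traces and using \eqref{eq:half}, we find
\[ (z/\bar z)^2\,F(0,-1)=\tau(\kappa)\,\overline{F(2,-1)} . \]
Now $F(0,-1)=|z|^2\bar z\neq0$ by \eqref{eq:F}. So this equation determines $\tau(\kappa)$.

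\paragraph{Uniqueness.}
Let $\tau'$ be another extremal character satisfying \eqref{eq:planar}. Then $\tau'(t)=z\ne0$, and $\tau'(\kappa)=\tau(\kappa)$ by the previous step.

Let $\varphi\in G(S)$ with $S$ good and connected, and regard $(S,\varphi)$ as an open book. We use three results from contact topology.
\begin{itemize}
\item A negative stabilisation of an open book supports an overtwisted contact structure, see \cite{Et2}.
\item Every overtwisted contact structure on a closed $3$-manifold is supported by an open book with planar pages \cite{Et1}.
\item Two open books supporting the same contact structure have a common positive stabilisation \cite{Gi,BHH}.
\end{itemize}
Hence there are $\beta\in\Mod(P_n)$ and a good surface $S'$ with the following property. Some stabilisations $\varphi',\beta'\in G(S')$ of $\varphi$ and $\beta$ define the same mapping class. Thus $\varphi'=\kappa^m\beta'$ for some $m\in\Z$.

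By lemma~\ref{lem:markov}, each stabilisation multiplies the value of either character by $z$ or $\bar z$. So
\[ z^p\bar z\,\tau(\varphi)=\tau(\kappa)^mz^q\,\tau(\beta) \]
for some integers $p,q\ge0$. The same equation holds for $\tau'$, with the same $p,q,m$ and $\beta$. Therefore $\tau'(\varphi)=\tau(\varphi)$. \hfill$\Box$

\subsection{Proofs of theorem \ref{thm:RT} and corollary \ref{cor}}

\begin{proof}[Proof of theorem \ref{thm:RT}]
By lemmas~\ref{lem:F} and~\ref{lem:RT}, $\tau_\cC$ is extremal, and $\tau_\cC(\psi)=|\tau_\cC(t)|^2=1/\dim\cC\neq0$.

Conversely, suppose that $\tau(t)\neq0$ and $\tau(\psi)\neq0$. Let $(\cE,\vartheta)$ be given by theorem~\ref{thm:main}. By lemma~\ref{lem:F} we have $\chi^2=1$, so $\chi$ defines a $\Z/2$-grading of $\cE$. There are two cases.

If $f$ is present, then $\chi_f=-1$. The even part $\cC$ of $\cE$ contains exactly one object of each class. So it is modular, and $\vartheta=\theta$ on it.

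If $f$ is absent, let $\cC$ be $\cE$ with the braiding of any two odd objects multiplied by $-1$. This is again a unitary braiding, and it has the same double braidings. So $\cC$ is modular and pure braids act as before. The canonical ribbon twist of $\cC$ is $\theta\chi=\vartheta$.

In both cases $\tau$ satisfies \eqref{eq:planar} for $\cC$ with its ribbon twist. So does $\tau_\cC$, by lemma~\ref{lem:RT}. The uniqueness statement in theorem~\ref{thm:main} gives $\tau=\tau_\cC$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
If $|\tau(t)|\geq\varepsilon$, then $\dim\cE\leq2\varepsilon^{-2}$. There are finitely many fusion rings of bounded Frobenius--Perron dimension. Each has finitely many categorifications, and each of these has finitely many braidings \cite{ENO}. The universal grading group is finite, so there are finitely many balancings. The pair determines $\tau$, which proves the finiteness.

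The number $|z|^{-2}$ is the sum of $d_W^2$ over representatives of the classes. If it is less than $2$, there is only one class. Then $z=1$, so every $t_\gamma$ is trivial in $M$ and $\tau$ is trivial. This proves a).

For b), a diagonal argument gives a subsequence converging to a character of $G$. Decompose it into extremal characters. By a), only countably many of them are non-zero on $t$.
\end{proof}

\subsection{Examples}\label{sec:ex}

For the $SU(2)$ theory at level $k$ we have
\[ |\tau_\cC(t)|=\sqrt{\tfrac{2}{k+2}}\,\sin\tfrac{\pi}{k+2}. \]
The bound $1/\sqrt2$ in corollary~\ref{cor} is attained at $k=1$.

To see that the condition on $\psi$ is needed, let the mapping class group of a surface with one boundary component act on winding number functions modulo $N$. These form a torsor over $H^1$ with coefficients in $\Z/N\Z$. The proportion $\tau(\varphi)$ of fixed points of $\varphi$ does not change when handles are added. It is multiplicative, and hence an extremal character. A twist fixes a function $w$ exactly when $w$ vanishes on its curve, so $\tau(t)=1/N$.

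Orient the four curves of $\psi$ as the boundary of the four-holed sphere. Then $\psi$ fixes $w$ exactly when $w(a)=w(b)=-w(c)=-w(d)$. On the other hand, the four winding numbers add up to $\pm2$ by the Poincar\'e--Hopf theorem. Hence $\tau(\psi)=1/4$ for $N=2$, and $\tau(\psi)=0$ for $N\geq3$. For $N\geq3$ this character comes from a balanced pair but is not of the form $\tau_\cC$.

Finally, some condition on $t$ is needed for any finiteness statement. For each prime $p$, the indicator function of the level $p$ subgroup is multiplicative, hence an extremal character. All of these characters vanish on $t$.

\end{document}
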